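\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\title{Instance-Optimal Quantum State Tomography\\ with Single-Copy Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study learning a $d$-dimensional quantum state $\rho$ in trace norm from $n$ copies that are measured one at a time. The optimal rate is known in the worst case over all states, or over all states of a given rank, and in both cases adaptive measurements do not improve it. We determine the rate at each individual state. If $\rho$ has eigenvalues $\lambda_1\ge\dots\ge\lambda_d$, the local minimax error is, up to universal constants,
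\[
\min_{0\le r\le d}\Big\{\sqrt{d/n}\,\Big(\sum_{j\le r}\lambda_j^{1/3}\Big)^{3/2}+\sum_{j>r}\lambda_j\Big\}
\]
for every $\rho$, $d$ and $n$. One adaptive scheme attains this error at all states without any prior information. No scheme does better, even if it is told a small neighborhood that contains the state.

The copy complexity of a state is therefore governed by its R\'enyi entropy of order $1/3$. With collective measurements the order becomes $1/2$. It follows that adaptivity does help in trace norm. It improves the rate for every polynomially decaying spectrum, and it can save a factor of order $d^2$ in copies, which is the most possible.
\end{abstract}

\section{Introduction}

Tomography, the reconstruction of a quantum state from copies of it, is the quantum counterpart of learning a distribution. With joint measurements on all copies, $\Theta(d^2/\eps^2)$ copies are needed for error $\eps$ in trace norm \cite{HHJWY,OW}. Most experiments cannot store many copies, so they measure each copy separately and keep only the outcome.

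The worst case of this single-copy model is well understood. A fixed measurement achieves $O(d^3/\eps^2)$ copies \cite{KRT,GKKT}. Chen, Huang, Li, Liu and Sellke \cite{CHLLS} proved that this is optimal even when each measurement is chosen using the earlier outcomes. Nayak and Zhou \cite{NZ} recently extended this to states of rank $r$, where the answer is $\Theta(dr^2/\eps^2)$, again with or without adaptivity.

The hard instances in these results have essentially flat spectra. Thermal states and noisy preparations of pure states are different: they have full rank, and their eigenvalues are spread over many scales. Zhao \cite{Zhao} obtained minimax rates under spectral decay, but only among non-adaptive designs. For the related task of state certification there is an instance-by-instance theory \cite{CLO,OWad}. For tomography, to our knowledge, two basic questions have remained open. How many copies does a given state require? And is adaptivity still useless once we leave the worst case?

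\textbf{Our contributions}\quad We answer both questions. Write $\|\rho\|_q=(\sum_j\lambda_j^q)^{1/q}$, also for $q<1$. After the smallest eigenvalues, of total mass $\Theta(\eps)$, are discarded, the number of copies that $\rho$ requires is of order
\[
d\,\|\rho\|_{1/3}/\eps^2 .
\]
The upper bound is attained by one scheme for all $\rho$. The lower bound holds for all adaptive schemes in a small neighborhood of $\rho$. Neither bound has a logarithmic factor, a second-order term or a minimum sample size. For flat spectra we recover the single-copy results of \cite{CHLLS,NZ}.

We compare this rate with those of non-adaptive and collective schemes. For example, when $\lambda_j\propto j^{-2}$ and $d$ is large, non-adaptive schemes need $\Theta(d/\eps^4)$ copies, adaptive schemes need $\Theta(d/\eps^3)$, and collective schemes need $\Theta(d\log^2(1/\eps)/\eps^2)$.

\textbf{Our techniques}\quad We build on the approach of Chen, Kairouz and \"Ozg\"ur \cite{CKO} to estimating a classical distribution $p$ from $b$-bit messages. Their scheme first localizes $p$ and then refines the estimate. Under $\ell_1$ loss it gives symbol $j$ a share of the samples proportional to $p_j^{1/3}$. Their lower bound, for $\ell_2$ loss, applies the van Trees inequality to a sub-model fitted to $p$.

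A state has no known symbols to which samples could be assigned, and a single pilot round locates its eigenvectors too coarsely unless $n$ is large. We therefore nest the two steps. Each refinement removes a subspace of twice the previous dimension, and this localizes the next refinement. The mass left behind by an imperfect removal is at most the error already committed, so these errors sum geometrically.

For the lower bound we use a sub-model of congruences $(I+K)\rho(I+K)^\dagger$, which needs neither an eigenvalue gap nor full rank. The sub-model in \cite{CKO} treats the $h$ largest coordinates alike and loses a logarithm in the choice of $h$. We give each eigenvector its own amplitude, and no logarithm is lost.

\subsection{Notation and Setup}

Throughout, $d\ge2$ and $\rho$ is a density matrix on $\mathbb{C}^d$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_d$. We write $\|\cdot\|_1$ for the trace norm and $\|\cdot\|_\op$ for the operator norm. The constants $c,C,C_0,\dots$ and those hidden by $\lesssim$ and $\asymp$ are universal unless stated otherwise.

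A scheme measures at most $n$ copies and outputs a matrix $\hat\rho$. Replacing $\hat\rho$ by a nearest density matrix at most doubles the error. We consider three classes of possibly randomized schemes.
\begin{itemize}
\item An \emph{adaptive} scheme ($\mathsf{seq}$) applies a POVM to each copy in turn, chosen as a function of the earlier outcomes.
\item A \emph{non-adaptive} scheme ($\mathsf{ind}$) chooses all its single-copy POVMs in advance.
\item A \emph{collective} scheme ($\mathsf{col}$) applies an arbitrary POVM to $\rho^{\otimes n}$.
\end{itemize}
For a set $\mathcal{C}$ of states, $R_n^{\mathsf{seq}}(\mathcal{C})$ is the infimum of all $\eps$ such that some adaptive scheme has $\|\hat\rho-\sigma\|_1\le\eps$ with probability at least $2/3$ on every input $\sigma\in\mathcal{C}$. We define $R_n^{\mathsf{ind}}$ and $R_n^{\mathsf{col}}$ likewise. The sets we use are
\[
\N(\rho)=\{\sigma:\ \lambda_j/2\le\lambda_j(\sigma)\le2\lambda_j\text{ for all }j\},\qquad
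\N(\rho,\delta)=\{\sigma\in\N(\rho):\ \|\sigma-\rho\|_1\le\delta\}.
\]

\subsection{Related works}

Worst-case rates for measurements on $t$ copies at a time were obtained in \cite{CLL,PSW,KLMR,NZ}. Keskin et al.\ \cite{KLMR} show that their lower bound already holds near any state whose smallest eigenvalue has order $1/d$. The lower bounds of \cite{KLMR,NZ} go through Fisher information, and \cite{NZ} is the closest to ours. Our information bound is a weighted form of the Gill--Massar inequality \cite{GM}. It plays the role that the quantized Fisher information bound of \cite{BHO} plays in \cite{CKO}. Pairing the error with a matrix of small operator norm, to pass to the trace norm, is a device also used in \cite{ADLY}.

Adaptivity is known to help for infidelity. Repeatedly projecting onto the estimated low-eigenvalue subspace is the idea behind the algorithms of \cite{CHLLS,FO} for that loss, and our scheme shares it. What is new here is the choice of subspace dimensions and sample sizes, and an analysis that is tight at every state. Advantages of adaptivity have also been shown for specially structured families of states \cite{Goldar}. Our separations hold on unitarily invariant sets, against all non-adaptive single-copy measurements. Chen, Gong and Zhou \cite{CGZ} use coarse tomography followed by local estimation for instance-optimal shadow tomography, in a high-precision regime.

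\paragraph{Organization} Section~\ref{sec:results} states the theorems and Section~\ref{sec:ex} evaluates them on examples. Section~\ref{sec:scheme} describes the scheme, Section~\ref{sec:upper} analyzes it, and Section~\ref{sec:lower} proves the lower bound. The appendices treat non-adaptive and collective schemes and prove the technical lemmas.

\section{Main results}\label{sec:results}

For real $n>0$, define
\[
\Psi_n(\rho)=\min_{0\le r\le d}\Big\{\sqrt{d/n}\,\Big(\sum_{j\le r}\lambda_j^{1/3}\Big)^{3/2}+\sum_{j>r}\lambda_j\Big\}.
\]

\begin{theorem}[Local upper bound]\label{thm:upper}
For all $d$ and $n$ there is an adaptive single-copy scheme, depending only on $d$ and $n$, such that for every state $\rho$,
\[
\|\hat\rho-\rho\|_1\le C\,\Psi_n(\rho)\quad\text{with probability at least }1-e^{-d}.
\]
\end{theorem}

\begin{theorem}[Local minimax lower bound]\label{thm:lower}
For all $d$, $n$ and $\rho$,
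\[
R_n^{\mathsf{seq}}\big(\N(\rho,\Psi_n(\rho))\big)\ge c\,\Psi_n(\rho).
\]
\end{theorem}

Every $\sigma\in\N(\rho)$ has $\Psi_n(\sigma)\le2\Psi_n(\rho)$, so the theorems give $R_n^{\mathsf{seq}}(\N(\rho))\asymp\Psi_n(\rho)$. Knowing the spectrum within a factor of two therefore improves the optimal error by at most a constant factor.

To express this in copies, let $\rho_{-\eps}$ be obtained from $\rho$ by setting to zero as many of the smallest eigenvalues as possible, subject to removing mass at most $\eps$. By definition, $\Psi_n(\rho)\le\eps$ implies $n\ge d\|\rho_{-\eps}\|_{1/3}/\eps^2$, and this in turn implies $\Psi_n(\rho)\le2\eps$.

\begin{corollary}
To reach error $\eps$ on $\N(\rho)$ with adaptive single-copy measurements, $C d\|\rho_{-c\eps}\|_{1/3}/\eps^2$ copies are sufficient and $c\,d\|\rho_{-C\eps}\|_{1/3}/\eps^2$ copies are necessary.
\end{corollary}

Here $\|\rho\|_{1/3}=\exp(2H_{1/3}(\rho))$, where $H_{1/3}$ is the R\'enyi entropy of order $1/3$. The next two theorems, proved in Appendix~\ref{app:other}, give the benchmarks on either side.

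\begin{theorem}[Non-adaptive schemes]\label{thm:ind}
For $d\ge4$ and all $n$ and $\rho$,
\[
\sum_j\min\Big\{\lambda_j,\sqrt{d\lambda_2/n}\Big\}\ \lesssim\ R_n^{\mathsf{ind}}(\N(\rho))\ \lesssim\ \sum_j\min\Big\{\lambda_j,\sqrt{d/n}\Big\}.
\]
\end{theorem}

The two sides match when $\lambda_2$ is bounded below. The upper bound is essentially known \cite{GKKT,Zhao}, and the lower bound is a pointwise companion to that of \cite{Zhao}.

\begin{theorem}[Collective schemes]\label{thm:col}
Let $\Psi_n^{\mathsf{col}}(\rho)=\sum_j\min\{\lambda_j,\sqrt{d\lambda_j/n}\}$. One collective scheme has error at most $C\Psi_n^{\mathsf{col}}(\rho)$ with probability at least $2/3$ for every $\rho$. Moreover, $R_n^{\mathsf{col}}\big(\N(\rho,\Psi_n^{\mathsf{col}}(\rho))\big)\ge c\,\Psi_n^{\mathsf{col}}(\rho)$ for all $d$, $n$ and $\rho$.
\end{theorem}

At high accuracy the collective copy complexity is thus $d\|\rho\|_{1/2}/\eps^2$, and joint measurements save a factor of order $\|\rho\|_{1/3}/\|\rho\|_{1/2}$ at $\rho$.

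\section{Examples}\label{sec:ex}

\begin{corollary}[Low rank]
If $\rho$ has rank $r$, then $\Psi_n(\rho)\le\min\{1,\sqrt{dr^2/n}\}$. The two sides have the same order when the nonzero eigenvalues are equal.
\end{corollary}

This follows from $\|\rho\|_{1/3}\le r^2$ and Lemma~\ref{lem:phi} below. It recovers the bound $\Theta(dr^2/\eps^2)$.

\begin{corollary}[Polynomial decay]
Fix $\alpha>1$ and let $\lambda_j\propto j^{-\alpha}$. Suppose $d\ge4$ and $2d\le n\le d^{1+\alpha}$, and put $x=d/n$. The minimax errors on $\N(\rho)$ have the following orders, with constants depending on $\alpha$.
\begin{center}
\begin{tabular}{llll}
\toprule
non-adaptive & $x^{(\alpha-1)/(2\alpha)}$ for all $\alpha$ & & \\
adaptive & $x^{(\alpha-1)/(\alpha+1)}$ if $\alpha<3$ & $\sqrt{x}\log^{3/2}(1/x)$ if $\alpha=3$ & $\sqrt{x}$ if $\alpha>3$\\
collective & $x^{(\alpha-1)/\alpha}$ if $\alpha<2$ & $\sqrt{x}\log(1/x)$ if $\alpha=2$ & $\sqrt{x}$ if $\alpha>2$\\
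\bottomrule
\end{tabular}
\end{center}
\end{corollary}

Each entry is obtained by summing powers of $j$. Adaptivity improves the exponent for every $\alpha>1$. For $\alpha>3$, adaptive single-copy measurements are as good as collective ones.

\begin{corollary}[The largest gain from adaptivity]
Let $d\ge4$ and $\rho=(1-d^{-2})P/2+I/d^3$, where $P$ is a projector of rank two. For $\eps\le c/d^2$, reaching error $\eps$ on $\N(\rho)$ takes $\Theta(d/\eps^2)$ copies adaptively and $\Theta(d^3/\eps^2)$ copies non-adaptively.
\end{corollary}

Indeed, $\|\rho\|_{1/3}\asymp1$, while the lower bound of Theorem~\ref{thm:ind} is at least of order $d\min\{d^{-3},\sqrt{d/n}\}$. No larger gap is possible. For small $\eps$, every $\N(\rho)$ requires $\Omega(d/\eps^2)$ copies, and $O(d^3/\eps^2)$ non-adaptive measurements always suffice.

\section{The nested localization-refinement scheme}\label{sec:scheme}

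\paragraph{The basic measurement} Let $\Pi$ project onto a subspace $V$, and let $\gamma_V$ be the standard complex Gaussian measure on $V$. Since $\int gg^\dagger\gamma_V(dg)=\Pi$, the operators $gg^\dagger\gamma_V(dg)$ together with $I-\Pi$ form a POVM. We record $Y=gg^\dagger-\Pi$ on outcome $g$, and $Y=0$ on the remaining outcome. This is a form of the uniform POVM of \cite{GKKT}. Its noise depends only on the mass of $\rho$ in $V$.

\begin{lemma}\label{lem:meas}
Let $\ell=\Tr(\Pi\rho)$. Each of the following holds with probability at least $1-e^{-5d}$.
\begin{enumerate}
\item[(i)] If $f$ is the frequency of the outcome $\Pi$ when $N$ copies are measured with $\{\Pi,I-\Pi\}$, then $|f-\ell|\le\ell/2+20d/N$.
\item[(ii)] If $S$ is the average of $Y$ over $N$ copies, then $\|S-\Pi\rho\Pi\|_\op\le C_0(\sqrt{d\ell/N}+d/N)$.
\end{enumerate}
\end{lemma}

Fix $C_1\ge1$ with $C_0(C_1^{-1/2}+C_1^{-1})\le1/48$.

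\paragraph{One run} A run has a parameter $\tau\in(0,1]$. Start with $\Pi_0=I$. For $a=0,1,2,\dots$, put $r_a=2^a$ and perform the following two steps.

\begin{enumerate}
\item \textbf{Localization.} Measure $\lceil40d/(r_a\tau)\rceil$ copies with $\{\Pi_a,I-\Pi_a\}$. Let $f_a$ be the frequency of $\Pi_a$ and put $u_a=2f_a+r_a\tau$. If $u_a\le4r_a\tau$, set $A=a$ and stop.
\item \textbf{Refinement.} Put
\[
\eta_a=(r_a^2\tau^2u_a)^{1/3},\qquad n_a=\lceil C_1d\,\eta_a/\tau^2\rceil .
\]
Apply the basic measurement for $\Pi_a$ to $n_a$ copies, and let $S_a$ be the average. Regard $S_a$ as an operator on the range of $\Pi_a$. Let $P_a$ project onto the eigenvectors of its $\min\{r_a,\operatorname{rank}\Pi_a\}$ largest eigenvalues, and set $\Pi_{a+1}=\Pi_a-P_a$.
\end{enumerate}
The output of the run is
\[
\hat\rho_\tau=\sum_{a<A}\big(S_a-\Pi_{a+1}S_a\Pi_{a+1}\big).
\]
A run stops when $\Pi_a=0$ at the latest, so it has at most $\log_2d+2$ stages. Note that $n_a$ is proportional to $r_a(u_a/r_a)^{1/3}$. This is the cube-root allocation of \cite{CKO}, applied to $r_a$ directions that share a mass of about $u_a$.

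\paragraph{Choosing $\tau$} Let $C_2\ge1$ be the constant of Lemma~\ref{lem:run} below. Put $n'=n/(8C_2)$ and $\tau_{\min}=(d/n')^{3/4}$. We perform a run on fresh copies for each value
\[
\tau=2^k\tau_{\min}\le\min\{1,\sqrt d\,\tau_{\min}\},\qquad k=0,1,2,\dots,
\]
in decreasing order of $\tau$, until the runs end or the $n$ copies are used up. The scheme returns the output of the last completed run, or $I/d$ if there is none. It uses $O(\log^2d)$ rounds of adaptivity.

\section{Analysis of the trace-norm error (proof of Theorem~\ref{thm:upper})}\label{sec:upper}

We work with an equivalent form of the rate. For $\tau>0$ let
\[
\Phi(\tau)=\sum_j\min\{\lambda_j,\ \tau^{2/3}\lambda_j^{1/3}\}.
\]
The function $\Phi$ is continuous and nondecreasing, $\Phi(\tau)/\tau$ is nonincreasing, and
\begin{equation}\label{eq:range}
\min\{1,\tau^{2/3}\}\le\Phi(\tau)\le\min\{1,(d\tau)^{2/3}\}.
\end{equation}
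Hence for each real $n>0$ there is a unique $\tau_n>0$ with $\Phi(\tau_n)=n\tau_n^2/d$.

\begin{lemma}\label{lem:phi}
$\Psi_n(\rho)\le\Phi(\tau_n)\le\frac32\Psi_n(\rho)$.
\end{lemma}

The second lemma is a Hardy-type inequality for the tail sums $t_a=\sum_{j>r_a/2}\lambda_j$.

\begin{lemma}\label{lem:hardy}
For every $\tau>0$ and $a\ge0$ we have $\min\{r_a\tau,t_a\}\le2\Phi(\tau)$. Moreover,
\[
\sum_{a:\ r_a\tau\le3t_a}(r_a^2\tau^2t_a)^{1/3}\lesssim\Phi(\tau).
\]
\end{lemma}

Call a run \emph{good} if every use of Lemma~\ref{lem:meas} in it succeeds.

\begin{lemma}\label{lem:run}
There is a universal $C_2\ge1$ such that a good run with parameter $\tau\le1$ uses at most $C_2d\,\Phi(\tau)/\tau^2$ copies and satisfies $\|\hat\rho_\tau-\rho\|_1\le C_2\Phi(\tau)$.
\end{lemma}

\begin{proof}
Let $\ell_a=\Tr(\Pi_a\rho)$ and $\Delta_a=S_a-\Pi_a\rho\Pi_a$.

\emph{Accuracy of one stage.} Lemma~\ref{lem:meas}(i) gives $\ell_a\le u_a\le3\ell_a+2r_a\tau$. For $a<A$ we also have $u_a>4r_a\tau$, and therefore
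\begin{equation}\label{eq:stage}
r_a\tau\le\eta_a\le u_a\le6\ell_a .
\end{equation}
By the choice of $n_a$,
\[
\frac{d\ell_a}{n_a}\le\frac{\tau^2u_a}{C_1\eta_a}=\frac{\eta_a^2}{C_1r_a^2},\qquad
\frac{d}{n_a}\le\frac{\tau^2}{C_1\eta_a}\le\frac{\eta_a}{C_1r_a}.
\]
So Lemma~\ref{lem:meas}(ii) gives
\begin{equation}\label{eq:op}
r_a\|\Delta_a\|_\op\le\eta_a/48\qquad(a<A).
\end{equation}

\emph{The remaining mass.} The projector $P_a$ selects the top eigenvalues of $S_a$. By Weyl's inequality,
\[
\Tr(P_a\rho)\ge\sum_{j\le r_a}\lambda_j(\Pi_a\rho\Pi_a)-2r_a\|\Delta_a\|_\op .
\]
Since $\lambda_j(\Pi_a\rho\Pi_a)\le\lambda_j$ for all $j$, this yields $\ell_{a+1}\le t_{a+1}+\eta_a/24$. Setting $\eta_{-1}=0$, we have
\begin{equation}\label{eq:leak}
\ell_a\le t_a+\eta_{a-1}/24\qquad(0\le a\le A).
\end{equation}

\emph{Summing over stages.} Fix $a<A$. If $t_a\le\eta_{a-1}/24$, then \eqref{eq:stage} and \eqref{eq:leak} give $\eta_a\le\eta_{a-1}/2$. Otherwise they give $u_a\le12t_a$, so $r_a\tau\le3t_a$ and $\eta_a\le(12r_a^2\tau^2t_a)^{1/3}$. In both cases
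\[
\eta_a\le\tfrac12\eta_{a-1}+(12r_a^2\tau^2t_a)^{1/3}\,\mathbf 1\{r_a\tau\le3t_a\}.
\]
Summing and applying Lemma~\ref{lem:hardy}, we obtain $\sum_{a<A}\eta_a\lesssim\Phi(\tau)$. At the last stage $\ell_A\le u_A\le4r_A\tau$. Together with \eqref{eq:leak} and Lemma~\ref{lem:hardy}, this gives
\[
\ell_A\le4\min\{r_A\tau,t_A\}+\eta_{A-1}/24\lesssim\Phi(\tau).
\]

\emph{Error and cost.} By telescoping,
\[
\hat\rho_\tau-\rho=\sum_{a<A}\big(P_a\Delta_a+\Pi_{a+1}\Delta_aP_a\big)-\Pi_A\rho\Pi_A .
\]
Each $P_a$ has rank at most $r_a$. By \eqref{eq:op}, the trace norm of the right side is at most $\sum_{a<A}\eta_a/24+\ell_A\lesssim\Phi(\tau)$. The localization steps use $O(d/\tau)$ copies and the refinement steps use $O(d\sum_{a<A}\eta_a/\tau^2)$. Both are $O(d\Phi(\tau)/\tau^2)$, because $\Phi(\tau)\ge\tau$ by \eqref{eq:range}.
\end{proof}

We can now prove Theorem~\ref{thm:upper}. By the definition of $\Psi$, we have $\Psi_{n'}(\rho)\le\sqrt{8C_2}\,\Psi_n(\rho)$. If $n'<d$, there are no runs and the output is $I/d$. Since $\tau_d=1$, Lemma~\ref{lem:phi} gives $\Psi_{n'}(\rho)\ge\Psi_d(\rho)\ge2/3$, so an error of at most $2$ meets the claim.

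Suppose $n'\ge d$, and imagine all runs being completed on an unlimited supply of copies. They use Lemma~\ref{lem:meas} at most $(1+\frac12\log_2d)(2\log_2d+4)\le3d^2$ times, each time on fresh copies. Thus all runs are good with probability at least $1-3d^2e^{-5d}\ge1-e^{-d}$. Assume that they are.

Let $\tau^*=\tau_{n'}$. By \eqref{eq:range}, $\tau_{\min}\le\tau^*\le\min\{1,\sqrt d\,\tau_{\min}\}$, so one of the runs has parameter $\tau^\circ\in(\tau^*/2,\tau^*]$. Doubling $\tau$ at least halves $\Phi(\tau)/\tau^2$. The runs up to and including $\tau^\circ$ therefore use at most
\[
2C_2d\,\frac{\Phi(\tau^\circ)}{(\tau^\circ)^2}\le8C_2d\,\frac{\Phi(\tau^*)}{(\tau^*)^2}=8C_2n'=n
\]
copies. Hence the last run completed within the budget has parameter at most $\tau^*$. Its error is at most $C_2\Phi(\tau^*)\le\frac32C_2\Psi_{n'}(\rho)\lesssim\Psi_n(\rho)$. \qed

\section{The local minimax lower bound (proof of Theorem~\ref{thm:lower})}\label{sec:lower}

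Work in a basis where $\rho=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$. Split the indices into $H=\{1,\dots,\lfloor d/2\rfloor\}$ and $B=\{\lfloor d/2\rfloor+1,\dots,d\}$. Let $e_1\ge\dots\ge e_d\ge0$ be amplitudes with $e_i\le\lambda_i$, to be chosen at the end. Put $s=\sum_ie_i$ and $s_H=\sum_{i\in H}e_i$, and assume $s>0$. Then $s\le1$, $s_H\ge s/3$ and $|B|\ge d/2$. Ratios $0/0$ are read as $0$.

\paragraph{Constructing the sub-model} Let $\theta\in[-1,1]^{B\times H}$ have independent entries with density $\cos^2(\pi x/2)$. The entries are bounded and centered, so $\E\|\theta\|_\op\lesssim\sqrt d$ \cite[Section 4.4]{Ver}. Fix a universal $D\ge1$ such that
\[
\Theta=\{\theta\in[-1,1]^{B\times H}:\|\theta\|_\op\le D\sqrt d\}
\]
has probability at least $0.995$. Fix an integer $M$ such that, among $M$ independent trials with success probability at least $2/3$, more than half succeed with probability at least $0.995$. Put $\kappa=\min\{1/(10D),(12M)^{-1/2}\}$.

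Let $K=K_\theta$ be the $d\times d$ matrix with entries
\[
K_{ji}=\frac{\kappa\,e_i}{\lambda_i\sqrt d}\,\theta_{ji}\qquad(j\in B,\ i\in H),
\]
and zeros elsewhere. Define
\[
\rho_\theta=\frac{(I+K)\rho(I+K)^\dagger}{Z_\theta},\qquad Z_\theta=1+\sum_{i\in H}\lambda_i\sum_{j\in B}K_{ji}^2\in[1,1+\kappa^2s].
\]
This is a state for every $\theta$ in the cube.

Now let $\theta\in\Theta$. Then $\|K\|_\op\le1/10$, so $\lambda_j(\rho_\theta)$ lies between $0.8\lambda_j$ and $1.21\lambda_j$. Summing the norms of the columns gives $\|K\rho\|_1\le\kappa s$. Therefore
\[
\|\rho_\theta-\rho\|_1\le(2+\|K\|_\op)\|K\rho\|_1+(Z_\theta-1)\le s/4 ,
\]
and $\rho_\theta\in\N(\rho,s/4)$.

\paragraph{Bounding the trace-norm error} The transcript of a scheme consists of its randomness and its outcomes. Let $\mathcal{I}_{ji}$ be the Fisher information of the transcript about $\theta_{ji}$, averaged over the prior. Give coordinate $(j,i)$ the weight $w_{ji}=e_i/(|B|s_H)$. The weights sum to one.

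\begin{lemma}\label{lem:vt}
Suppose a scheme has error at most $\eps$ with probability at least $2/3$ on every state in $\N(\rho,s/4)$, and that $\sum_{j,i}w_{ji}\mathcal{I}_{ji}\le12\kappa^2$. Then $\eps\ge\kappa s/(600D)$.
\end{lemma}

\begin{proof}
Repeat the scheme $M$ times independently. Let $\hat\theta$ be a point of $\Theta$ such that $\rho_{\hat\theta}$ is within $\eps$ of more than half of the outputs, and let $\hat\theta=0$ if there is no such point. Define
\[
L=\sum_{j,i}w_{ji}(\hat\theta_{ji}-\theta_{ji})^2\in[0,4].
\]
The prior of each coordinate has Fisher information $\pi^2$. Apply the scalar van Trees inequality \cite{GL} with the other coordinates fixed, and average over them by Jensen's inequality. This gives $\E(\hat\theta_{ji}-\theta_{ji})^2\ge1/(\pi^2+M\mathcal{I}_{ji})$. By Jensen's inequality again,
\begin{equation}\label{eq:vt}
\E L\ge\frac1{\pi^2+12M\kappa^2}\ge\frac1{11}.
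\end{equation}

With probability at least $0.99$, we have $\theta\in\Theta$ and more than half of the outputs are within $\eps$ of $\rho_\theta$. On this event some output is within $\eps$ of both $\rho_\theta$ and $\rho_{\hat\theta}$, so $\|\rho_\theta-\rho_{\hat\theta}\|_1\le2\eps$.

Write $\hat K=K_{\hat\theta}$. Since $\hat KK=\hat K^2=0$, the $B\times H$ block of $(I-\hat K)(\rho_\theta-\rho_{\hat\theta})$ equals that of $(K-\hat K)\rho/Z_\theta$. The latter matrix vanishes outside this block. Hence
\[
\|(K-\hat K)\rho\|_1\le Z_\theta\|I-\hat K\|_\op\cdot2\eps\le2.4\,\eps .
\]
The entries of $(K-\hat K)\rho$ in the block are $\kappa e_i(\theta_{ji}-\hat\theta_{ji})/\sqrt d$. Pair this block with $\theta-\hat\theta$, whose operator norm is at most $2D\sqrt d$, to get
\[
\frac{\kappa|B|s_H}{\sqrt d}\,L\le2D\sqrt d\cdot2.4\,\eps .
\]
So $L\le29D\eps/(\kappa s)$ on the event. Thus $\E L\le29D\eps/(\kappa s)+0.04$, and \eqref{eq:vt} gives the claim.
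\end{proof}

\paragraph{Bounding the Fisher information} Consider one copy. Refining a POVM cannot decrease Fisher information, so we may assume that it has the form $vv^\dagger\mu(dv)$ with $\int vv^\dagger\mu(dv)=I$. Put $y=(I+K)^\dagger v$. The outcome has density $q(v)/Z_\theta$ with respect to $\mu$, where
\[
q(v)=\sum_l\lambda_l|y_l|^2,\qquad
\frac{\partial q(v)}{\partial\theta_{ji}}=\frac{2\kappa e_i}{\sqrt d}\operatorname{Re}(\bar y_iv_j).
\]
The score is $\partial\log q$ minus its mean, and $Z_\theta\ge1$. The information $J_{ji}(\theta)$ in this outcome therefore satisfies
\begin{equation}\label{eq:fi}
J_{ji}(\theta)\le\frac{4\kappa^2e_i^2}{d}\int\frac{|y_i|^2|v_j|^2}{q(v)}\,\mu(dv),
\end{equation}
where the integral is over $\{q>0\}$. We have
\[
\sum_{i\in H}e_i^3|y_i|^2\le q(v)\max_i\frac{e_i^3}{\lambda_i},\qquad\int|v_j|^2\mu(dv)=1 .
\]
It follows that, for every POVM and every $\theta$,
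\[
\sum_{j,i}w_{ji}J_{ji}(\theta)\le\frac{4\kappa^2}{d\,s_H}\max_i\frac{e_i^3}{\lambda_i}.
\]
In an adaptive scheme, the score of the transcript is the sum of the conditional scores of the outcomes. These are martingale differences, so their second moments add. The last bound holds conditionally on every history, which gives
\begin{equation}\label{eq:total}
\sum_{j,i}w_{ji}\mathcal{I}_{ji}\le\frac{12\kappa^2n}{d\,s}\max_i\frac{e_i^3}{\lambda_i}.
\end{equation}

\paragraph{Optimizing the amplitudes} Choose $e_i=\min\{\lambda_i,\tau_n^{2/3}\lambda_i^{1/3}\}$. Then $e_i^3/\lambda_i\le\tau_n^2$ and $s=\Phi(\tau_n)=n\tau_n^2/d$, so the right side of \eqref{eq:total} is at most $12\kappa^2$. By Lemma~\ref{lem:phi}, $s/4\le\Psi_n(\rho)\le s$. Lemma~\ref{lem:vt} now shows that error $\eps$ on $\N(\rho,\Psi_n(\rho))$ requires $\eps\ge\kappa\Psi_n(\rho)/(600D)$. \qed

\section{Conclusion and open problems}

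We have found the local minimax rate of single-copy tomography in trace norm, up to universal constants, at every state and every sample size. It depends on the state through a truncated one-third norm, and in general it cannot be reached without adaptivity.

We do not know the pointwise rate for measurements on $t$ copies at a time, which must interpolate between $\Psi_n$ and $\Psi_n^{\mathsf{col}}$. It is also open how few rounds of adaptivity suffice at all sample sizes, and whether the gap in Theorem~\ref{thm:ind} for small $\lambda_2$ can be closed.

\appendix

\section{Proofs of Theorems~\ref{thm:ind} and~\ref{thm:col}}\label{app:other}

Both upper bounds use soft thresholding.

\begin{lemma}\label{lem:thr}
Let $X$ have singular values $x_1\ge x_2\ge\cdots$, and let $\|W-X\|_\op\le\delta$. Form $\tilde X$ from $W$ by replacing each singular value $x$ with $(x-\delta)_+$. Then
\[
\|\tilde X-X\|_1\le8\sum_j\min\{x_j,\delta\},\qquad
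\|\tilde X\tilde X^\dagger-XX^\dagger\|_1\le8\sum_jx_j\min\{x_j,\delta\}.
\]
\end{lemma}

\begin{proof}
We have $\|\tilde X-X\|_\op\le2\delta$. By Weyl's inequality, the $j$th singular value of $\tilde X$ is at most $x_j$. Let $r=\#\{j:x_j>\delta\}$. Write $X=X_0+X_1$ and $\tilde X=\tilde X_0+\tilde X_1$, where $X_0$ and $\tilde X_0$ keep the top $r$ singular values. Both remainders have operator norm at most $\delta$, so $\|\tilde X_0-X_0\|_\op\le4\delta$.

This difference has rank at most $2r$, so the first norm is at most $8r\delta+2\sum_{j>r}x_j$. For the second, use $XX^\dagger=X_0X_0^\dagger+X_1X_1^\dagger$ and the same identity for $\tilde X$. The norm is at most $4\delta(\|X_0\|_1+\|\tilde X_0\|_1)+2\sum_{j>r}x_j^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ind}}

The upper bound is trivial for $n<d$. For $n\ge d$, apply Lemma~\ref{lem:meas}(ii) with $\Pi=I$, and then Lemma~\ref{lem:thr} with $X=\rho$ and $\delta=2C_0\sqrt{d/n}$.

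For the lower bound, assume $\lambda_2>0$ and take $e_i=\min\{\lambda_i,\sqrt{d\lambda_2/n}\}$. Modify the scheme so that it applies one Haar-random unitary to all copies and undoes it on the output. The guarantee is preserved, since $\N(\rho)$ is unitarily invariant.

The integrand in \eqref{eq:fi} is homogeneous of degree two in $v$, and $\int\|v\|^2\mu(dv)=d$. Averaging over the unitary therefore turns the integral into an expectation over a standard complex Gaussian vector $v$.

Since $d\ge4$, the indices $1$ and $2$ lie in $H$. Also $q\ge\lambda_2(|y_1|^2+|y_2|^2)$. Given $(v_j)_{j\in B}$, the variables $y_i$ for $i\in H$ are independent complex Gaussians with unit variance and means $m_i=\sum_jK_{ji}v_j$. By Anderson's inequality, the conditional mean of $(|y_1|^2+|y_2|^2)^{-1}$ is at most its value for zero means, which is $1$. So the conditional mean of $|y_i|^2/q$ is at most $(1+|m_i|^2)/\lambda_2$. This follows from independence for $i>2$, and it is immediate for $i\le2$.

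Finally, $\E|v_j|^2|m_i|^2\le2\sum_lK_{li}^2\le2\kappa^2\le1$. Summing \eqref{eq:fi} over the $n$ copies gives
\[
\mathcal{I}_{ji}\le\frac{8\kappa^2ne_i^2}{d\lambda_2}\le8\kappa^2 ,
\]
and Lemma~\ref{lem:vt} applies. \qed

\subsection{Proof of Theorem~\ref{thm:col}}

For the upper bound we follow the reduction to pure states in \cite{PSTW}. It uses the following result of \cite{TWZ}: there is a channel that, for every $\rho$, maps $\rho^{\otimes n}$ to $\E(\psi\psi^\dagger)^{\otimes n}$, where $\psi\in\mathbb{C}^d\otimes\mathbb{C}^d$ is a Haar-random purification of $\rho$. View $\psi$ as a $d\times d$ matrix $X$ with $XX^\dagger=\rho$.

On the symmetric subspace, measure with $(gg^\dagger)^{\otimes n}\gamma(dg)/n!$, where $\gamma$ is standard complex Gaussian on $\mathbb{C}^d\otimes\mathbb{C}^d$. This is a form of Hayashi's measurement \cite{Hay}. Given $\psi$, the outcome has density $|\psi^\dagger g|^{2n}/n!$ with respect to $\gamma$. It is therefore distributed as
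\[
g=\xi X+G-\zeta X .
\]
Here $G$ is a standard complex Gaussian matrix, $\zeta=\Tr(X^\dagger G)$ is a standard complex Gaussian scalar, and $|\xi|^2$ has the Gamma law with shape $n+1$. Since $\|X\|_\op\le1$, with probability at least $2/3$,
\[
\Big\|\frac{g}{\sqrt n}-\frac{\xi}{|\xi|}X\Big\|_\op\le\frac{\big||\xi|-\sqrt n\big|+|\zeta|+\|G\|_\op}{\sqrt n}\le C\sqrt{d/n}.
\]
Threshold $g/\sqrt n$ at this level to obtain $\tilde X$, and output $\tilde X\tilde X^\dagger$. The second bound of Lemma~\ref{lem:thr}, with $x_j=\sqrt{\lambda_j}$, gives the claim.

For the lower bound take $e_i=\min\{\lambda_i,\sqrt{d\lambda_i/n}\}$. The state $\rho_\theta$ is purified by the normalization of $\phi_\theta=(I+K)\rho^{1/2}$. By the quantum Fisher information bound \cite{BC}, any measurement on $n$ copies of this pure state has information at most $4n\|\partial\phi_\theta\|_2^2/\|\phi_\theta\|_2^2$. Hence
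\[
\mathcal{I}_{ji}\le\frac{4\kappa^2ne_i^2}{d\lambda_i}\le4\kappa^2 ,
\]
and Lemma~\ref{lem:vt} applies. \qed

\section{Proof of technical lemmas}

\subsection{Proof of Lemma~\ref{lem:meas}}

We use Bernstein's inequality \cite[Theorem 2.10]{BLM}. Suppose i.i.d.\ real variables satisfy $\E|X|^k\le\frac{k!}{2}vb^{k-2}$ for all $k\ge2$. Then with probability at least $1-2e^{-x}$, the average of $N$ of them is within $\sqrt{2vx/N}+bx/N$ of its mean. We take $x=10d$.

For (i), use $v=\ell$ and $b=1$, and note that $\sqrt{2\ell x/N}\le\ell/2+x/N$.

For (ii), outcome $g$ has density $g^\dagger\rho g$ with respect to $\gamma_V$. Wick's formula gives $\int gg^\dagger(g^\dagger\rho g)\gamma_V(dg)=\ell\Pi+\Pi\rho\Pi$, so $\E Y=\Pi\rho\Pi$. Let $u\in V$ be a unit vector. Under $\gamma_V$, the variable $|u^\dagger g|^2$ is standard exponential and $\E(g^\dagger\rho g)^2\le2\ell^2$. By Cauchy--Schwarz,
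\[
\E|u^\dagger Yu|^k\le\sqrt{(2k)!}\,\sqrt2\,\ell\le\sqrt2\,2^kk!\,\ell .
\]
So we may take $v=12\ell$ and $b=2$. The unit sphere of $V$ has a $1/4$-net with at most $9^{2d}$ points, and the operator norm of a Hermitian matrix is at most twice the largest modulus of its quadratic form on the net. The union bound gives failure probability at most $2\cdot9^{2d}e^{-10d}\le e^{-5d}$. \qed

\subsection{Proof of Lemma~\ref{lem:phi}}

Write $\tau=\tau_n$ and $\varphi=\Phi(\tau)=n\tau^2/d$. For each $r$ put
\[
h_r=\sqrt{d/n}\Big(\sum_{j\le r}\lambda_j^{1/3}\Big)^{3/2},\qquad T_r=\sum_{j>r}\lambda_j .
\]
Then $\tau^{2/3}\sum_{j\le r}\lambda_j^{1/3}=\varphi^{1/3}h_r^{2/3}$, and hence
\[
\varphi\le\varphi^{1/3}h_r^{2/3}+T_r ,
\]
with equality for $r=\#\{j:\lambda_j>\tau\}$. For this $r$ the equality forces $h_r\le\varphi$, so $h_r+T_r\le\varphi^{1/3}h_r^{2/3}+T_r=\varphi$. For an arbitrary $r$, Young's inequality gives $\varphi\le\varphi/3+2h_r/3+T_r$, so $\varphi\le\frac32(h_r+T_r)$. \qed

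\subsection{Proof of Lemma~\ref{lem:hardy}}

Write $\Phi=\Phi(\tau)$, and set $\lambda_j=0$ for $j>d$. If $\lambda_j\le\tau$ for all $j>r_a/2$, then $t_a\le\Phi$. Otherwise more than $r_a/2$ eigenvalues exceed $\tau$. Each of them contributes at least $\tau$ to $\Phi$, so $r_a\tau\le2\Phi$. This proves the first claim. It also shows that every $a$ in the sum has $r_a\tau\le6\Phi$.

Let $z_j=\lambda_j^{1/3}\mathbf 1\{\lambda_j>\tau\}$, which is nonincreasing in $j$, and let $j_b=\lfloor r_b/2\rfloor+1$. The eigenvalues that are at most $\tau$ sum to at most $\Phi$. Grouping the others into the blocks $r_b/2<j\le r_b$ gives
\[
t_a\le\Phi+\sum_{b\ge a}r_bz_{j_b}^3 .
\]
By subadditivity of the cube root, the sum in the lemma is at most
\[
\Phi^{1/3}\sum_{a:\ r_a\tau\le6\Phi}(r_a\tau)^{2/3}+\tau^{2/3}\sum_{b\ge0}r_b^{1/3}z_{j_b}\sum_{a\le b}r_a^{2/3}
\ \lesssim\ \Phi+\tau^{2/3}\sum_{b\ge0}r_bz_{j_b}.
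\]
The terms $b=0$ and $b=1$ of the last sum are $z_1$ and $2z_2$. For $b\ge2$, monotonicity gives $r_bz_{j_b}\le4\sum_{r_b/4<j\le r_b/2}z_j$. Hence $\sum_br_bz_{j_b}\le6\sum_jz_j$. Since $\tau^{2/3}\sum_jz_j\le\Phi$, the lemma follows. \qed

\end{document}
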